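\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\kk}{\mathbf k}
\newcommand{\ii}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\U}{\mathbf U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bR}{\overline{\mathcal R}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\sM}{\mathscr M}
\newcommand{\sP}{\mathscr P}
\newcommand{\sU}{\mathscr U}
\newcommand{\sW}{\mathscr W}
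\newcommand{\fE}{\mathsf E}
\newcommand{\fF}{\mathsf F}
\newcommand{\fH}{\mathsf H}
\newcommand{\fK}{\mathsf K}
\newcommand{\slt}{\mathfrak{sl}(2)}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\newcommand{\bmat}[3]{\begin{bmatrix}#1;#2\\#3\end{bmatrix}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\title{An abelian categorification of the entire integral form\\ of a quantum Kac--Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

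\begin{document}
\maketitle

\begin{abstract}
For every symmetrizable Cartan matrix we construct an abelian monoidal category whose Grothendieck ring is the entire, non-idempotented, Lusztig integral form of the quantum group. For $\slt$ it contains Khovanov's categorification of the Cartan subalgebra as a monoidal Serre subcategory. Dropping equivariance gives a categorification of the Kostant form of the enveloping algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

Khovanov~\cite{Kh2} recently showed that a colimit $\Coh^T_{\PP}$ of categories of equivariant coherent sheaves on projective spaces has Grothendieck ring $\U^0_{\cA}(\slt)$, the Cartan part of Lusztig's integral form of quantum $\slt$. This settled one half of a question which he attributes in~\cite{Kh1} to Mart\'inez Ruiz and to Guti\'errez, Mart\'inez, Szwej and Wildon~\cite{GMSW}. The other half asks for a categorification of the entire form $\U_{\cA}(\slt)$. The same problem for the Kostant form is posed in~\cite{KMZ}. In the categorifications of~\cite{Lau,KL3,Rou} the Cartan part is replaced by idempotents. Qin~\cite{Qin} keeps it, and realizes quantum groups of type ADE as quotients of Grothendieck rings, in a setting adapted to the dual canonical basis.

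We categorify the entire form $\U_{\cA}$ for every symmetrizable Kac--Moody algebra, over any algebraically closed field. Our main result, Theorem~\ref{thm_main}, gives an abelian monoidal category $\sU$, with biexact tensor product and finite-dimensional hom spaces, such that
\[
K_0(\sU)\cong\U_{\cA}.
\]
All of Lusztig's generators are classes of objects. For $\slt$ the category $\Coh^T_{\PP}$ is a monoidal Serre subcategory of $\sU$, and the relation $EF-FE=\frac{K-K^{-1}}{q-q^{-1}}$ lifts to a nonsplit exact sequence
\[
0\lra\cO_{\PP^1}\lra\fE\star\fF\lra\fF\star\fE\lra0 .
\]

In Section~\ref{sec_KLR} we let the dots of a Khovanov--Lauda--Rouquier (KLR) algebra move on $\PP^1$, which produces sheaves of algebras on products of projective spaces. In Section~\ref{sec_half} we use modules that are constant in the first dot to categorify $\U^+_{\cA}$ by an abelian category of finite length. In Section~\ref{sec_whole} two copies of this category act by induction and by restriction. The restricted dots form a divisor, and this is how the Cartan category enters. Section~\ref{sec_noneq} treats the Kostant form.

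Our results concern the algebra structure. We do not lift the comultiplication, which is done for the Cartan part in~\cite[Section~4]{Kh2}, and we do not obtain the biadjointness of $\fE$ and $\fF$ suggested in~\cite{KMZ}.

\section{The integral form and its Cartan part}

\subsection{Lusztig integral form \texorpdfstring{$\U_{\cA}$}{U(A)}}

Fix a generalized Cartan matrix $(a_{ij})_{i,j\in I}$, with $I$ finite, and positive integers $d_i$ with $d_ia_{ij}=d_ja_{ji}$. Put $\cA=\Z[q,q^{-1}]$ and $q_i=q^{d_i}$, and let $[n]_i!$ be the balanced factorial in $q_i$. For $\lambda=\sum_j\lambda_jj\in\Z[I]$ write $\langle i,\lambda\rangle=\sum_ja_{ij}\lambda_j$ and $|\lambda|=\sum_j\lambda_j$.

The $\Q(q)$-algebra $\U$ has generators $E_i,F_i$ and commuting invertible generators $K_i$. The relations are
\begin{equation}\label{eq_rel}
K_iE_j=q_i^{a_{ij}}E_jK_i,\qquad K_iF_j=q_i^{-a_{ij}}F_jK_i,\qquad
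E_iF_j-F_jE_i=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\end{equation}
together with the Serre relations $\sum_{r+s=1-a_{ij}}(-1)^rE_i^{(r)}E_jE_i^{(s)}=0$ for $i\ne j$ and the same relations for the $F_i$. Here $E_i^{(n)}=E_i^n/[n]_i!$. The subalgebras $\U^+,\U^-,\U^0$ generated by the $E_i$, the $F_i$ and the $K_i^{\pm1}$ satisfy $\U=\U^0\U^-\U^+$. The form $\U_{\cA}$ is the $\cA$-subalgebra generated by all $E_i^{(n)}$, $F_i^{(n)}$ and
\[
\bmat{K_i}{c}{n}=\frac1{[n]_i!}\prod_{r=c-n+1}^{c}\frac{q_i^rK_i-q_i^{-r}K_i^{-1}}{q_i-q_i^{-1}},\qquad c\in\Z,\ n\ge0 .
\]
It contains $K_i^{\pm1}$. The three families generate the subalgebras $\U^+_{\cA},\U^-_{\cA},\U^0_{\cA}$.

\subsection{The Cartan category}

Let $\kk$ be an algebraically closed field and $T=\mathbb G_m$. Sheaves and modules are coherent and $T$-equivariant unless we say otherwise, and $q$ denotes the twist by the character of weight one. Pushforwards along finite maps are often omitted from the notation.

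For $i\in I$ let $C_i$ be a projective line with homogeneous coordinates $u_i,v_i$ of weights $d_i,-d_i$. Its points are said to have colour $i$. For $\nu\in\N[I]$ set
\[
X_\nu=\prod_i\mathrm{Sym}^{\nu_i}C_i=\prod_i\PP\bigl(\kk[u_i,v_i]_{\nu_i}\bigr).
\]
On each factor $\cO(-1)$ is the tautological bundle. For $\lambda\in\Z[I]$ let $\cG\{\lambda\}$ be the twist of a sheaf $\cG$ on $X_\nu$ by $\boxtimes_i\cO(\langle i,\lambda\rangle)$. On a product of several such spaces, $\{\lambda\}_\nu$ is the twist along the factor $X_\nu$.

Multiplication of binary forms, that is, addition of divisors, gives finite maps $X_\mu\times X_\nu\to X_{\mu+\nu}$. It identifies the pullback of $\cO(-1)$ with $\cO(-1)\boxtimes\cO(-1)$ in an associative way. Multiplication by $u_iv_i$ embeds $X_\nu$ in $X_{\nu+2i}$, compatibly with these identifications. Let $\XX$ be the union of the $X_\nu$ along these embeddings. It has one component for each class of $\nu$ modulo $2$.

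A sheaf on $\XX$ is an object of the colimit of the categories of sheaves on the $X_\nu$ under pushforward, summed over the components. Let $\sH$ be the category of sheaves on $\XX$. It is abelian and symmetric monoidal under convolution, which is biexact. The twists $\{\lambda\}$ give an action of $\Z[I]$ on $\sH$ by monoidal autoequivalences. For $\slt$ we have $\sH=\Coh^T_{\PP}$.

\begin{prop}\label{prop_cartan}
There is an isomorphism $K_0(\sH)\cong\U^0_{\cA}$ of $\cA$-free algebras under which
\begin{equation}\label{eq_norm}
[\cO_{X_{ni}}(c-n+1)]\longmapsto\bmat{K_i}{c}{n}.
\end{equation}
The twist $\{\lambda\}$ corresponds to the automorphism $K_i\mapsto q_i^{\langle i,\lambda\rangle}K_i$.
\end{prop}

\begin{proof}
For $\slt$, \cite[Theorem~3.6]{Kh2} gives an isomorphism taking $[\cO_{\PP^n}(-c)]$ to Lusztig's element with parameters $(c,n)$, and this algebra is $\cA$-free~\cite[Proposition~5.3]{GMSW}. The automorphism $K\mapsto-K^{-1}$ replaces $(c,n)$ by $(n-1-c,n)$. The composite satisfies~\eqref{eq_norm}. In general, the equivariant projective bundle theorem shows that $K_0(\sH)$ is the tensor product over $i\in I$ of the base changes of this ring along $q\mapsto q_i$. The same holds for $\U^0_{\cA}$. The last claim follows from~\eqref{eq_norm} with $n=1$.
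\end{proof}

\section{Sheaves of KLR algebras on products of projective spaces}\label{sec_KLR}

\subsection{The algebras \texorpdfstring{$\cR_\nu$}{R(nu)} and their charts}

For $i\ne j$ put $\mathbf Q_{ij}=u_i^{-a_{ij}}v_j^{-a_{ji}}+v_i^{-a_{ij}}u_j^{-a_{ji}}$ if $a_{ij}\neq0$, and $\mathbf Q_{ij}=1$ otherwise. This form is $T$-invariant. Its zero divisor $Z_{ij}\subset C_i\times C_j$ contains no fibre of either projection. Two points of different colours $i,j$ are \emph{linked} if they form a point of $Z_{ij}$. Each point is linked to finitely many others.

Let $n=|\nu|$. Let $C^\nu$ be the disjoint union of the varieties $C^{\ii}=C_{i_1}\times\dots\times C_{i_n}$ over all words $\ii$ with sum $\nu$. The group $S_n$ acts on $C^\nu$, with quotient map $\pi:C^\nu\to X_\nu$. Order $I$, and put $b_{ii}=1$, $b_{ij}=a_{ij}$ for $i<j$, and $b_{ij}=0$ for $i>j$. Let $\cL$ be the line bundle on $C^\nu$ whose restriction $\cL_{\ii}$ to $C^{\ii}$ has degree $\sum_{l<k}b_{i_ki_l}$ on the $k$-th factor.

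\begin{definition}
Let $\cR_\nu\subset\mathcal End_{\cO_{X_\nu}}(\pi_*\cL)$ be the sheaf of subalgebras generated by $\pi_*\cO$ and the following local sections, for all $\ii$ and $k$:
\begin{itemize}
\item if $i_k=i_{k+1}$, the endomorphisms of $\cL_{\ii}$ that are linear over $s_k$-invariant functions;
\item if $i_k\ne i_{k+1}$, the $\cO$-linear maps $\cL_{\ii}\to s_k^*\cL_{s_k\ii}$, required to vanish along the divisor $Z_{i_ki_{k+1}}$ in the factors $k,k+1$ when $i_k>i_{k+1}$.
\end{itemize}
\end{definition}
Since $\pi_*\cO\subset\cR_\nu$, every $\cR_\nu$-module is a sheaf on $C^\nu$.

\medskip\noindent{\bf Charts.}
A \emph{chart} is a choice, for each $i$, of coordinates $(u,v)$ obtained from $(u_i,v_i)$ by an element of $SL_2(\kk)$. It determines the affine open subset of each $X_\nu$ consisting of divisors that avoid the points $v=0$. These subsets cover $X_\nu$, and they need not be $T$-stable. Put $x=u/v$ and trivialize $\cO(1)$ by $v$. The sections of $\cR_\nu$ on the chart form the algebra $R_\nu$ of operators on $\Pol_\nu=\bigoplus_{\ii}\kk[x_1,\dots,x_n]e(\ii)$ generated by $\Pol_\nu$ and the operators
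\[
\tau_ke(\ii)=\begin{cases}(x_k-x_{k+1})^{-1}(1-s_k)e(\ii),&i_k=i_{k+1},\\
s_ke(\ii),&i_k<i_{k+1},\\
s_k\,Q_{i_ki_{k+1}}(x_k,x_{k+1})e(\ii),&i_k>i_{k+1}.\end{cases}
\]
Here $Q_{ij}$ is the dehomogenization of $\mathbf Q_{ij}$. So $R_\nu$ is the KLR algebra of the polynomials $Q_{ij}$. On the \emph{standard chart} $(u_i,v_i)$ it is the graded algebra of~\cite{KL2}.

Write $e(\mu,\nu)$ for the image of $1$ under $R_\mu\otimes R_\nu\to R_{\mu+\nu}$. The following facts hold for arbitrary polynomials $Q_{ij}(x,y)=Q_{ji}(y,x)$; see~\cite[Section~3.2]{Rou} and~\cite[Section~2]{KL1}.
\begin{enumerate}
\item[(R1)] $R_\nu$ is free as a left and as a right $\Pol_\nu$-module on elements $\tau_w$, $w\in S_n$. Modulo shorter terms, $\tau_wf=w(f)\tau_w$ for $f\in\Pol_\nu$, and a word in the $\tau_k$ equals $\tau_w$ if it is a reduced word for $w$ and is zero if it is not reduced.
\item[(R2)] $R_{\mu+\nu}e(\mu,\nu)$ and $e(\mu,\nu)R_{\mu+\nu}$ are free over $R_\mu\otimes R_\nu$.
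\item[(R3)] $R_\nu$ has an anti-involution $\psi$ fixing $\Pol_\nu$ and all $\tau_k$.
\end{enumerate}
We add two elementary observations.
\begin{enumerate}
\item[(S1)] If $z\in C^\nu$ and $z_k,z_{k+1}$ are not linked, then the stalks at $z$ and $s_kz$ of any left or right $\cR_\nu$-module are isomorphic, semilinearly over $s_k$. Indeed, $s_ke(\ii)\in R_\nu$ if $i_k=i_{k+1}$, and otherwise $\tau_k^2e(\ii)=Q_{i_ki_{k+1}}e(\ii)$ is invertible at $z$.
\item[(S2)] If $X$ is an irreducible variety, the support of a nonzero coherent subsheaf of $\cG\boxtimes\cO_X$ contains a slice $\{y\}\times X$. Indeed, the associated subvarieties of $\cG\boxtimes\cO_X$ are the products of those of $\cG$ with $X$.
\end{enumerate}

\noindent{\bf One colour.}
For $\nu=ni$ we have $\cL=\cO(0,1,\dots,n-1)$. Its space of sections $V_n$ has character $[n]_i!$. On any chart $V_n$ is spanned by the monomials $\prod_kx_k^{r_k}$ with $r_k<k$, which form a basis of $\Pol_{ni}$ over the symmetric polynomials. The nilHecke algebra $R_{ni}$ is the full endomorphism algebra of this free module. Therefore
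\begin{equation}\label{eq_nil}
P_i^{(n)}:=\pi_*\cL\cong V_n\otimes\cO_{X_{ni}},\qquad \cR_{ni}\cong\End(V_n)\otimes\cO_{X_{ni}} .
\end{equation}

\begin{remark}
Up to reflection, the algebra $\End(V_n)$ of global sections is the double nilCoxeter algebra of~\cite{KMZ}. It also appears as the core of the $\slt$-action of Elias and Qi~\cite{EQ} on the nilHecke algebra. Sheaves of Hecke algebras attached to a curve go back to Ginzburg, Kapranov and Vasserot~\cite{GKV}. The curve KLR algebras of~\cite{MM} are different objects, defined by Borel--Moore homology.
\end{remark}

\subsection{Induction, restriction and right modules}

On $C^\mu\times C^\nu\subset C^{\mu+\nu}$, the bundle $\cL$ differs from $\cL\boxtimes\cL$ by a line bundle pulled back from $X_\nu$. Hence the maps $R_\mu\otimes R_\nu\to R_{\mu+\nu}$ glue. We obtain adjoint functors of induction and restriction,
\[
M\circ N=\cR_{\mu+\nu}e(\mu,\nu)\otimes_{\cR_\mu\boxtimes\cR_\nu}(M\boxtimes N),\qquad \Res_{\mu,\nu}Y=e(\mu,\nu)Y .
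\]
They are exact by (R2), and $\circ$ is associative. Induction of right modules is defined in the same way.

\begin{lem}\label{lem_mackey}
Let $M,N$ be modules over $\cR_{\nu_1},\cR_{\nu_2}$. Then $\Res_{\mu_1,\mu_2}(M\circ N)$ has a natural filtration with quotients
\begin{equation}\label{eq_mackey}
\Ind\Bigl(\bigl(\Res_{\xi_1,\xi_2}M\bigr)\{\xi_3\}_{\xi_2}\boxtimes\Res_{\xi_3,\xi_4}N\Bigr),
\end{equation}
one for each solution of $\nu_1=\xi_1+\xi_2$, $\nu_2=\xi_3+\xi_4$, $\mu_1=\xi_1+\xi_3$, $\mu_2=\xi_2+\xi_4$. Here one induces from $(\xi_1,\xi_3)$ to $\mu_1$ and from $(\xi_2,\xi_4)$ to $\mu_2$. The filtration comes from a bimodule filtration of $e(\mu_1,\mu_2)\cR_{\nu_1+\nu_2}e(\nu_1,\nu_2)$ whose quotients are locally projective on each side.
\end{lem}

\begin{proof}
On a chart this is the Mackey filtration~\cite[Proposition~2.18]{KL1}, whose proof uses only (R1). One filters by the number $|\xi_2|$ of strands going from the first block to the second. The quotient~\eqref{eq_mackey} is generated by $\tau_w$, where $w$ moves the block $\xi_2$ to the right of the block $\xi_3$. Permutations shorter than $w$ lie in lower terms of the filtration.

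Now change the chart, and let $g=v'/v$. If $(i_k,i_{k+1})=(i,j)$, then
\[
\tau_k'e(\ii)\equiv g(x_{k+1})^{a_{ij}}\,\tau_ke(\ii)\quad\text{modulo functions}.
\]
For $i\neq j$ this holds because the sheaf of allowed maps $\cL_{\ii}\to s_k^*\cL_{s_k\ii}$ is $\cO_{C_i}(a_{ij})$, for either order of $i$ and $j$. For $i=j$ it follows from $\tau_k'=g(x_k)g(x_{k+1})^2\,\tau_k\,g(x_{k+1})^{-1}$. So, modulo shorter terms, $\tau_w$ is multiplied by $g^{\langle i,\xi_3\rangle}$ on each strand of colour $i$ in the block $\xi_2$. The product of these factors is the transition function of $\cO_{X_{\xi_2}}\{\xi_3\}$. On the standard chart $\tau_w$ has the same weight as the trivializing section of this bundle, so the identification is equivariant.
\end{proof}

\begin{lem}\label{lem_psi}
There are equivalences $M\mapsto M^\psi$ from left to right $\cR_\nu$-modules that preserve local projectivity. For modules $M,M',Y$ of degrees $\alpha,\alpha',\alpha+\alpha'$ one has
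\[
(M\circ M')^\psi\cong M^\psi\circ\bigl(M'^\psi\{-\alpha\}\bigr),\qquad
Y^\psi e(\alpha,\alpha')\cong(\Res_{\alpha,\alpha'}Y)^{\psi\boxtimes\psi}\{-\alpha\}_{\alpha'} .
\]
\end{lem}

\begin{proof}
Let $\cN$ be the line bundle on $C^\nu$ of degree $-\sum_{l<k}a_{i_ki_l}$ on the $k$-th factor of $C^{\ii}$. Use the standard chart to view line bundles as sheaves of rational functions. Then $\cR_\nu$ and $\cN\cR_\nu\cN^{-1}$ are subsheaves of the constant sheaf $R_\nu\otimes\kk(X_\nu)$. We check on generators that $\psi(\cR_\nu)=\cN\cR_\nu\cN^{-1}$.

Let $(i_k,i_{k+1})=(i,j)$. If $i\ne j$, then $\psi$ takes $\cO_{C_i}(a_{ij})\tau_ke(\ii)$ to $\cO_{C_i}(a_{ij})\tau_ke(s_k\ii)$. This is the conjugate of $\cO_{C_j}(a_{ji})\tau_ke(s_k\ii)$, since $\cN_{\ii}\otimes s_k^*\cN_{s_k\ii}^{-1}=\cO_{C_i}(a_{ij})\boxtimes\cO_{C_j}(-a_{ji})$.

If $i=j$, the generating sheaf is spanned over $s_k$-invariant functions by $x_{k+1}^r\tau_kx_k^s$ with $r,s\in\{0,1\}$. Up to sign these are the matrix units for the basis $1,x_{k+1}$ of sections of $\cO(0,1)$. The map $\psi$ takes them to the matrix units for $\cO(1,0)$, or equivalently for $\cO(0,-1)$. Conjugation by $\cN$ also replaces $\cO(0,1)$ by $\cO(0,-1)$.

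Put $M^\psi=\cN\otimes M$. The trivializing section of $\cN_{\ii}$ has weight $\sum_{l<k}d_{i_k}a_{i_ki_l}$, which does not depend on $\ii$, so the right action is equivariant. Both formulas follow from the equality $\cN=\cN\boxtimes\cN\{-\alpha\}$ on $C^\alpha\times C^{\alpha'}$.
\end{proof}

\subsection{Two homological lemmas}

\begin{lem}\label{lem_tor}
Fix a chart, and let $M$ be a left $R_\nu$-module, not necessarily finitely generated, that is flat over $\Pol_\nu$.
\begin{enumerate}
\item[(a)] $\Tor^{R_\nu}_{>0}(S,M)=0$ for every right module $S$ of finite projective dimension.
\item[(b)] If $M$ is finitely generated and has finite projective dimension, then $M$ is projective.
\end{enumerate}
\end{lem}

\begin{proof}
Write $R$ and $\Pol$ for the two rings. Let $t:R\to\Pol$ be the left coefficient of $\tau_{w_0}$, where $w_0$ is the longest permutation. By (R1), $t(rf)=t(r)w_0(f)$ for $f\in\Pol$, and $t(\tau_w\tau_{w'})=\delta_{ww',w_0}$ whenever $\ell(w)+\ell(w')\le\ell(w_0)$. So the matrix $(t(\tau_w\tau_{w'}))$ is invertible. If $M'$ is the $\Pol$-module $M$ twisted by $w_0$, we get an isomorphism of $R$-modules
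\[
R\otimes_{\Pol}M'\lra\Hom_{\Pol}(R,M),\qquad r\otimes m\longmapsto\bigl(r'\mapsto t(r'r)m\bigr).
\]
The natural map $M\to\Hom_{\Pol}(R,M)$ splits over $\Pol$. Thus $M$ embeds in a flat $R$-module with $\Pol$-flat cokernel. Iterating this and shifting dimensions proves (a).

Taking $M=\Pol$ in the displayed isomorphism, which uses only the $\Pol$-module structure, gives $R\cong\Hom_{\Pol}(R,\Pol)$. Hence in (b) we have $\Ext^{>0}_R(M,R)=\Ext^{>0}_{\Pol}(M,\Pol)=0$. Over the noetherian ring $R$, a finitely generated module of finite projective dimension $d>0$ has $\Ext^d_R(M,R)\ne0$.
\end{proof}

Fix $i\in I$. Let $e_n\in\cR_\nu$ be the sum of the $e(\ii)$ over words ending in $i^n$, and put $\bR_\nu=\cR_\nu/\cR_\nu e_1\cR_\nu$. For $\nu=\mu+ni$ consider the $(\cR_\mu\boxtimes\cR_{ni},\cR_\nu)$-bimodules
\[
B_n=\bR_\mu\otimes_{\cR_\mu}e(\mu,ni)\cR_\nu,\qquad B_n'=\bR_\mu\otimes_{\cR_\mu}e(ni,\mu)\cR_\nu .
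\]
Compute $B_ne_n$ and $B'_ne_n$ by Lemma~\ref{lem_mackey}. Tensoring with $\bR_\mu$ kills every term in which one of the last $n$ strands enters the block $\mu$. One term remains in each case:
\begin{equation}\label{eq_Be}
B_ne_n=\bR_\mu\boxtimes\cR_{ni},\qquad B_n'e_n\cong\bR_\mu\{ni\}\boxtimes\cR_{ni}.
\end{equation}
By adjunction we get a bimodule map $\rho_n:B_n\{ni\}_\mu\to B'_n$ that becomes an isomorphism after right multiplication by $e_n$. The next lemma adapts an exact sequence of Kang and Kashiwara~\cite{KK}; see~\cite{Ver} for related resolutions.

\begin{lem}\label{lem_rho}
The map $\rho_n$ is injective. On every chart, the right modules $\bR_\nu$ and $\coker\rho_n$ have finite projective dimension.
\end{lem}

\begin{proof}
Suppose $J=\ker\rho_n\neq0$. By (R2), on each chart $B_n$ is a direct sum of copies of $\bR_\mu\boxtimes\cO_{X_{ni}}$ as a sheaf on $X_\mu\times X_{ni}$. By (S2), the support of $J$ contains a pair $(D,D')$ such that no point of $D'$ is linked to a point of $D$. So the support in $C^\nu$ of the right module $J$ contains an ordering of $D+D'$. By (S1) we can move the points of $D'$ to the last $n$ positions. Then $Je_n\ne0$, a contradiction.

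We treat $\bR_\nu$ by induction on $|\nu|$, the case $\nu=0$ being clear. Let $\nu=j+\mu$. The summand $e(j,\mu)\bR_\nu$ is the quotient of $S=\bR_\mu\otimes_{\cR_\mu}e(j,\mu)\cR_\nu$ by $Se_1\cR_\nu$. If $j\ne i$, then $Se_1=0$ by Lemma~\ref{lem_mackey}, and the quotient is $S$. If $j=i$, the quotient is $\coker\rho_1$. Induction is exact and preserves projectives, so $S$, $B_1$ and $B_1'$ have finite projective dimension. As $\rho_1$ is injective, so does $\bR_\nu$. The same argument now applies to $B_n$, $B_n'$ and $\coker\rho_n$.
\end{proof}

\section{An abelian categorification of \texorpdfstring{$\U^+_{\cA}$}{U(+,A)}}\label{sec_half}

\subsection{Anchored modules}

\begin{definition}
A left $\cR_\nu$-module is \emph{anchored} if its restriction to each $C^{\ii}$ is a pullback along the projection that forgets the first coordinate. For $\nu=0$ there is no condition. Let $\sW_\nu$ be the category of anchored modules.
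\end{definition}

Pullback along a projection with fibre $\PP^m$ is exact and fully faithful, and its image is closed under extensions. So $\sW_\nu$ is closed under kernels, cokernels and extensions. In particular it is abelian.

\begin{lem}\label{lem_free}
Anchored modules are locally free on $C^\nu$. If $M$ and $N$ are anchored, so is $M\circ N$.
\end{lem}

\begin{proof}
Let $\Sigma\subset C^\nu$ be the closed set where $M$ is not locally free, and suppose $(z_1,\dots,z_n)\in\Sigma$. Then $(y,z_2,\dots,z_n)\in\Sigma$ for all $y$ of the colour of $z_1$. By (S1), $(z_2,\dots,z_n,y)\in\Sigma$ for all but finitely many $y$, and hence for all $y$. After $n$ such steps we find that $\Sigma$ contains a component of $C^\nu$. This contradicts generic freeness.

For the second claim apply Lemma~\ref{lem_mackey} with $|\mu_1|=1$. In each quotient the first coordinate is the first coordinate of $M$ or of $N$, and the twist does not involve it.
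\end{proof}

The total rank is additive on $\sW_\nu$ and positive on nonzero objects, so every object has finite length. If $L$ is simple, then $q^aL\not\cong L$ for $a\ne0$, as one sees from the fibres at $T$-fixed points. By Schur's lemma,
\begin{equation}\label{eq_schur}
\Hom(L,L)=\kk,\qquad \Hom(q^aL,L)=0\quad(a\ne0).
\end{equation}

Put $P_i=\cO_{C_i}$ and $P_{\ii}=P_{i_1}\circ\dots\circ P_{i_n}=\cR_\nu e(\ii)$. These modules are anchored.

\begin{definition}
Let $\sP_\nu$ be the Serre subcategory of $\sW_\nu$ generated by all $q^aP_{\ii}$, and let $\sP=\bigoplus_\nu\sP_\nu$.
\end{definition}

Since $\circ$ is exact, $\sP$ is monoidal. Choose a set $\mathbf B\ni\one$ of representatives of its simple objects up to shift. It is an $\cA$-basis of $K_0(\sP)$. By~\eqref{eq_nil} we have $P_{i^n}\cong[n]_i!\,P_i^{(n)}$. The module $P_i^{(n)}$ has rank one, so it is the only simple object of $\sP_{ni}$ up to shift.

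\medskip\noindent{\bf Families.}
Let $\cS$ be $\cO_{X_\gamma}$ or $\cR_\gamma$, and let $p:X_\mu\times X_\gamma\to X_\mu$ be the projection. An $\cR_\mu\boxtimes\cS$-module is \emph{anchored} if, as a sheaf on $C^\mu\times X_\gamma$, it is a pullback along the map forgetting the first coordinate of $C^\mu$. It is \emph{good} if it has a finite filtration with quotients $L\boxtimes G$, where $L\in\mathbf B$ and $G$ is an $\cS$-module.

\begin{lem}\label{lem_good}
\begin{enumerate}
\item[(a)] Good modules form a Serre subcategory of the category of anchored modules.
\item[(b)] If $M\in\sP_{\mu+\gamma}$, then $\Res_{\mu,\gamma}M$ is good.
\item[(c)] If $A$ is good, then $R^kp_*A\in\sP_\mu$ for all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) It suffices to show that an anchored submodule $A\subset L\boxtimes G$ has the form $L\boxtimes G'$. Let $(m)$ denote the twist by the $m$-th power of an ample bundle on $X_\gamma$. By flat base change, $p_*A(m)$ is an anchored submodule of $L\otimes H^0(G(m))$. By~\eqref{eq_schur} it equals $L\otimes V$ for a graded subspace $V$. For large $m$ the map $p^*p_*A(m)\to A(m)$ is onto. So $A=L\boxtimes G'$, where $G'$ is the image of $V\otimes\cO(-m)\to G$.

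(b) Restriction is exact and preserves anchored modules. By (a) we may take $M=P_{\ii}$. Then Lemma~\ref{lem_mackey} and induction on the length of $\ii$ give a filtration with quotients $P_{\mathbf j}\boxtimes G$.

(c) Use $R^kp_*(L\boxtimes G)=L\otimes H^k(G)$ and the long exact sequence.
\end{proof}

\subsection{The Grothendieck ring of \texorpdfstring{$\sP$}{P}}

Fix $i$. Say that an $\cR_\nu$-module $M$ is \emph{$n$-divisible} if $M=\cR_\nu e_nM$. For $0\le k\le\nu_i$ put
\[
\Theta_k(M)=B_k\otimes_{\cR_\nu}M=e_kM/\cR_{\nu-ki}\,e_{k+1}M ,
\]
and put $\Theta_k=0$ for $k>\nu_i$. By~\eqref{eq_Be} we have $B_ke_n=0$ for $k<n$. Therefore
\begin{equation}\label{eq_div}
M\text{ is $n$-divisible}\iff\Theta_k(M)=0\text{ for all }k<n.
\end{equation}
The functors $\Theta_k$ are exact on $\sW_\nu$, by Lemmas~\ref{lem_tor}(a), \ref{lem_rho} and~\ref{lem_free}. So the $n$-divisible objects form a Serre subcategory of $\sW_\nu$.

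\begin{prop}\label{prop_key}
Let $M\in\sP_{\mu+ni}$ be $n$-divisible, with $n\ge1$. There are $N\in\sP_\mu$ and a morphism $\phi:N\circ P_i^{(n)}\to M$ whose kernel and cokernel are $(n+1)$-divisible.
\end{prop}

\begin{proof}
Let $p:X_\mu\times X_{ni}\to X_\mu$ be the projection. We first show that $\Theta_n(M)$ is a pullback along $p$. The module $\coker\rho_n$ is killed by $e_n$, so $\coker\rho_n\otimes M=0$. Also $\Tor_1(\coker\rho_n,M)=0$, by Lemmas~\ref{lem_tor}(a) and~\ref{lem_rho}. Hence $\rho_n$ induces an isomorphism
\[
\Theta_n(M)\{ni\}_\mu\cong\bR_\mu\otimes_{\cR_\mu}\Res_{ni,\mu}M .
\]
By Lemma~\ref{lem_good}(b), $\Res_{ni,\mu}M$ is filtered by modules $P_i^{(n)}\boxtimes G$. These are pullbacks from $X_\mu$ by~\eqref{eq_nil}. So $\Res_{ni,\mu}M$ is a pullback from $X_\mu$, and so is $\Theta_n(M)$.

Now let $A=\Res_{\mu,ni}M$. By Lemma~\ref{lem_good}, all $R^kp_*A$ lie in $\sP_\mu$. Over a chart of $X_\mu$, compute them by a finite \v Cech complex. Its terms and its cohomology modules are flat over $\Pol_\mu$, by Lemma~\ref{lem_free}. By descending induction on the degree, so are its cycles and boundaries. Lemmas~\ref{lem_tor}(a) and~\ref{lem_rho} show that tensoring with $\bR_\mu$ commutes with the cohomology of this complex. Thus
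\begin{equation}\label{eq_proj}
\bR_\mu\otimes_{\cR_\mu}p_*A\cong p_*\Theta_n(M).
\end{equation}

The algebra $\End(V_n)$ acts on $p_*A$, so $p_*A=N\otimes V_n$ with $N\in\sP_\mu$. The counit $N\boxtimes P_i^{(n)}=p^*p_*A\to A$ is $\cR_\mu\boxtimes\cR_{ni}$-linear by~\eqref{eq_nil}, and gives $\phi$ by adjunction. By~\eqref{eq_Be} and~\eqref{eq_proj}, $\Theta_n(\phi)$ is the counit $p^*p_*\Theta_n(M)\to\Theta_n(M)$. This is an isomorphism by the first paragraph. For $k<n$, the functor $\Theta_k$ kills the source and the target of $\phi$. The claim follows from the exactness of the $\Theta_k$ and~\eqref{eq_div}.
\end{proof}

\begin{cor}\label{cor_gen}
Every object of $\sP$ is projective on every chart. The algebra $K_0(\sP)$ is generated by the classes $[P_i^{(n)}]$. The class of an object that is $1$-divisible for $i$ lies in $\sum_{n\ge1}K_0(\sP)[P_i^{(n)}]$.
\end{cor}

\begin{proof}
Use induction on $|\nu|$. Fix $i$, and consider $n$-divisible objects $M\in\sP_\nu$ with $n\geq1$, by descending induction on $n$. They vanish for $n>\nu_i$. Proposition~\ref{prop_key} gives
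\[
[M]=[N][P_i^{(n)}]-[\ker\phi]+[\coker\phi],
\]
which proves the last claim. By the two inductions, $N\circ P_i^{(n)}$, $\ker\phi$ and $\coker\phi$ are projective on each chart. So $M$ has finite projective dimension there, and is projective by Lemma~\ref{lem_tor}(b).

For $\nu\ne0$, a simple object of $\sP_\nu$ is a subquotient of some $q^aP_{\ii}$. It is therefore $1$-divisible for the last letter of $\ii$. The first two claims follow.
\end{proof}

\begin{thm}\label{thm_half}
There is an isomorphism of $\cA$-algebras $K_0(\sP)\cong\U^+_{\cA}$ that takes $[P_i^{(n)}]$ to $E_i^{(n)}$.
\end{thm}

\begin{proof}
By~\cite[Theorem~8]{KL2} and~\cite[Section~33.1]{Lus}, the Grothendieck ring of finitely generated graded projective modules over the algebras $R_\nu$ of the standard chart is $\U^+_{\cA}$, with $[R_i]=E_i$. By Corollary~\ref{cor_gen}, taking sections on this chart gives a surjective homomorphism $\Gamma:K_0(\sP)\to\U^+_{\cA}$ with $\Gamma[P_i^{(n)}]=E_i^{(n)}$. The source is $\cA$-free, and over $\Q(q)$ it is generated by the $[P_i]$. So $\Gamma$ is injective provided that the $[P_i]$ satisfy the Serre relations.

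Let $\nu=mi+j$ with $j\neq i$ and $m=1-a_{ij}$. We claim that $\bR_\nu=0$. Work on a chart. All $e(\ii)$ except $e(i^mj)$ vanish in $\overline R_\nu$. So the map $R_{mi}\otimes\kk[y]\to\overline R_\nu$, with $y=x_{m+1}$, is unital. Its kernel contains $Q_{ij}(x_m,y)$, because $Q_{ij}(x_m,y)e(i^mj)=\tau_me(i^{m-1}ji)\tau_m$. Write $Q_{ij}(x,y)=\sum_{r<m}c_r(y)x^r$. The source is a matrix algebra, and $1,x_m,\dots,x_m^{m-1}$ belong to the basis of $V_m$. So the $c_r(y)$ are matrix entries of $Q_{ij}(x_m,y)$, and they lie in the kernel. They have no common zero, since $Z_{ij}$ contains no fibre. This proves the claim.

Thus every object of $\sP_\nu$ is $1$-divisible for $i$. By Corollary~\ref{cor_gen}, $K_0(\sP_\nu)\otimes\Q(q)$ is spanned by the $m$ classes $[P_{\ii}]$ with $\ii$ ending in $i$. It surjects onto $\U^+_\nu$, which has dimension $m$. So $\Gamma$ is injective in degree $\nu$, and the Serre relation holds.
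\end{proof}

\section{A categorification of the entire integral form}\label{sec_whole}

\subsection{Induction and restriction as strong functors}

Let $\sM_\nu$ be the category of $\cR_\nu\boxtimes\cO$-modules on $X_\nu\times\XX$, defined as a colimit in the same way as $\sH=\sM_0$. It contains the $\cR_\nu$-modules, placed at the point $X_0\subset\XX$. Induction in the first factor and convolution in the second give a biexact monoidal structure $\circ$ on $\sM=\bigoplus_\nu\sM_\nu$. Let $\sigma_\lambda$ be the twist by $\{\lambda\}$ along $\XX$. These twists form an action of $\Z[I]$ on $\sM$ by monoidal autoequivalences.

Following Kock~\cite{Kock}, a \emph{strong functor} is a $\kk$-linear functor $\Phi:\sM\to\sM$ with natural maps
\[
Y'\circ\Phi(Y)\lra\Phi(Y'\circ Y),
\]
called its strength, that are associative and unital in $Y'$. They need not be invertible. Morphisms are natural transformations compatible with the strengths. Taking $Y'=q^a\one$ shows that strong functors and their morphisms commute with shifts.

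Let $\sE_\omega$, for $\omega\in\Z[I]$, be the category of strong functors that take each $\sM_\nu$ to $\sM_{\nu-\omega}$. We call $\omega$ the weight, and put $\sE=\bigoplus_\omega\sE_\omega$. Since $\circ$ is exact, $\sE$ is abelian, with kernels and cokernels computed objectwise. It is monoidal under composition, and $\Z[I]$ acts on it monoidally by $\Phi\{\lambda\}=\sigma_\lambda\Phi\sigma_{-\lambda}$. We use the twisted product
\begin{equation}\label{eq_star}
\Phi\star\Phi'=\Phi\,\bigl(\Phi'\{-\omega\}\bigr),\qquad\Phi\in\sE_\omega .
\end{equation}
Both bracketings of a triple product are canonically $\Phi\,\Phi'\{-\omega\}\,\Phi''\{-\omega-\omega'\}$, and the pentagon axiom follows from the coherence of the action. The product $\Phi\star\Phi'$ is exact in $\Phi$. It is exact in $\Phi'$ whenever $\Phi$ is an exact functor.

\medskip\noindent{\bf Standard objects.}
Let $A$ be a sheaf on $X_\beta\times X_\gamma\times X_\alpha$ with commuting actions of $\cR_\beta$ on the left and $\cR_\alpha$ on the right. For $Y\in\sM_{\mu+\alpha}$ put
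\[
\Phi_A(Y)=\cR_{\mu+\beta}e(\mu,\beta)\otimes_{\cR_\mu\boxtimes\cR_\beta}\bigl(A\{\beta\}_\alpha\otimes_{\cR_\alpha}\Res_{\mu,\alpha}Y\bigr),
\]
pushed forward along the addition map $X_\gamma\times X_\alpha\times\XX\to\XX$. Put $\Phi_A=0$ on $\sM_\nu$ if $\nu-\alpha\notin\N[I]$. The strength places new strands on the left:
\[
y'\circ(r\otimes a\otimes y)\longmapsto(1\boxtimes r)\otimes a\otimes(y'\circ y).
\]
Thus $\Phi_A\in\sE_{\alpha-\beta}$. It is an exact functor if $A$ is flat over $\cR_\alpha$. The assignment $A\mapsto\Phi_A$ preserves short exact sequences of such sheaves.

For $M\in\sP_\alpha$, $N\in\sP_\beta$ and $\cG\in\sH$ define
\[
\fE_M=\Phi_{M^\psi},\qquad \fF_N=\Phi_N=(-)\circ N,\qquad \fK_{\cG}=\Phi_{\cG}=(-)\circ\cG ,
\]
where the two unused degrees among $\alpha,\beta,\gamma$ are zero. By Corollary~\ref{cor_gen} these are exact functors, and they depend exactly on $M$, $N$ and $\cG$. The projection formula shows that $\Phi_A\{\lambda\}$ is obtained by twisting $A$ by $\{\lambda\}$ along both $X_\gamma$ and $X_\alpha$. Together with the associativity of tensor products and Lemma~\ref{lem_psi}, this gives
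\begin{gather}
\fE_M\star\fE_{M'}\cong\fE_{M\circ M'},\qquad\fF_N\star\fF_{N'}\cong\fF_{N'\circ N},\qquad\fK_{\cG}\star\fK_{\cG'}\cong\fK_{\cG\circ\cG'},\label{eq_prod}\\
\fE_M\star\fK_{\cG}\cong\fK_{\cG\{-\alpha\}}\star\fE_M,\qquad\fF_N\star\fK_{\cG}\cong\fK_{\cG\{\beta\}}\star\fF_N,\label{eq_comm}\\
\fK_{\cG}\star\fF_N\star\fE_M\cong\Phi_{N\boxtimes\cG\boxtimes M^\psi}.\label{eq_std}
\end{gather}
We call the object~\eqref{eq_std} \emph{standard} if $M,N\in\mathbf B$.

\begin{prop}\label{prop_EF}
For $M\in\sP_\alpha$ and $N\in\sP_\beta$, the object $\fE_M\star\fF_N$ has a filtration with quotients $\Phi_{A_\gamma}$, where $\gamma\le\alpha,\beta$ and
\[
A_\gamma=M^\psi e(\alpha-\gamma,\gamma)\otimes_{\cR_\gamma}\Res_{\beta-\gamma,\gamma}N .
\]
Terms with larger $|\gamma|$ come first. Each $\Phi_{A_\gamma}$ has a finite filtration with standard quotients.
\end{prop}

\begin{proof}
The functor takes $Y$ to $M^\psi\otimes_{\cR_\alpha}\Res_{\ast,\alpha}(Y\circ N)$. Apply Lemma~\ref{lem_mackey} with $\xi_4=\gamma$, $\xi_2=\alpha-\gamma$ and $\xi_3=\beta-\gamma$, and tensor with the flat module $M^\psi$. The quotient~\eqref{eq_mackey} becomes $\Phi_{A_\gamma}(Y)$, its twist being the one in the definition of $\Phi_{A_\gamma}$. Placing strands on the left changes neither the number of crossing strands nor the generator $\tau_w$. So the filtration and the identifications respect the strengths.

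The module $S=M^\psi e(\alpha-\gamma,\gamma)$ is flat over $\cR_\gamma$. By Lemma~\ref{lem_good}(b), $A_\gamma$ is filtered by sheaves $L\boxtimes(S\otimes_{\cR_\gamma}G)$ with $L\in\mathbf B$. Use $\psi$ to view $S$ as a left $\cR_{\alpha-\gamma}\boxtimes\cO_{X_\gamma}$-module. It is good by Lemmas~\ref{lem_psi} and~\ref{lem_good}(b). Present $G$ by finite sums of modules $q^a\cR_\gamma(-m)$. This exhibits $S\otimes_{\cR_\gamma}G$ as the cokernel of a map of good modules, so it is good by Lemma~\ref{lem_good}(a).

Hence $A_\gamma$ is filtered by sheaves $L\boxtimes\cG\boxtimes L'^\psi$ with $L,L'\in\mathbf B$. They are flat over $\cR_{\alpha-\gamma}$, so the filtration passes to $\Phi_{A_\gamma}$.
\end{proof}

Write $\fE_i^{(n)}$ and $\fF_i^{(n)}$ for the objects attached to $P_i^{(n)}$, and put $\fH_i(c,n)=\fK_{\cO_{X_{ni}}(c-n+1)}$. For $M=P_i$ and $N=P_j$ the proposition gives $\fE_i\star\fF_j\cong\fF_j\star\fE_i$ if $i\ne j$, and an exact sequence
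\begin{equation}\label{eq_ses}
0\lra\fH_i(0,1)\lra\fE_i\star\fF_i\lra\fF_i\star\fE_i\lra0 .
\end{equation}

\begin{remark}
For ordinary KLR algebras the first term of~\eqref{eq_ses} is a polynomial ring, and one obtains the familiar categorification of the $q$-boson relation; see~\cite{KK,Qun}. Here the affine line is replaced by $\PP^1$, whose two fixed points contribute $K_i$ and $K_i^{-1}$.
\end{remark}

\subsection{Morphisms between standard objects}

\begin{prop}\label{prop_hom}
Let $A=N\boxtimes\cG\boxtimes M^\psi$ and $A'=N'\boxtimes\cG'\boxtimes M'^\psi$ be as in~\eqref{eq_std}, of degrees $(\beta,\gamma,\alpha)$ and $(\beta',\gamma',\alpha')$. If $(\beta,\alpha)\neq(\beta',\alpha')$, then $\Hom_{\sE}(\Phi_A,\Phi_{A'})=0$. Otherwise this space is the space of bimodule maps $A\to A'$ on $X_\beta\times\XX\times X_\alpha$.
\end{prop}

\begin{proof}
We may assume that the weights $\alpha-\beta$ and $\alpha'-\beta'$ agree. Let $\eta:\Phi_A\to\Phi_{A'}$ be a morphism.

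\emph{Step 1: $\eta$ is determined by its values on $\cR_\alpha$-modules.}
Let $Y\in\sM_{\mu+\alpha}$. Let $Y'\in\sM_\mu$ be the pushforward of $(\Res_{\mu,\alpha}Y)(m)$ along the projection forgetting $X_\alpha$, and let $Y''=\cR_\alpha(-m)$. For large $m$ the natural map $Y'\boxtimes Y''\to\Res_{\mu,\alpha}Y$ is onto. It gives a map $Y'\circ Y''\to Y$, and the composite
\[
Y'\circ\Phi_A(Y'')\lra\Phi_A(Y'\circ Y'')\lra\Phi_A(Y)
\]
is onto, because it is obtained from that surjection by a right exact functor. So $\eta_{Y''}$ determines $\eta_Y$.

In particular, $\eta=0$ unless $\mu:=\alpha-\alpha'$ lies in $\N[I]$ and $\gamma+\alpha\equiv\gamma'+\alpha'$ modulo $2$. Assume both. After stabilizing $\cG$ and $\cG'$ we may suppose that $\gamma+\alpha=\gamma'+\alpha'=:\delta$.

\emph{Step 2: $\eta$ is determined by a map of kernels.}
On $\cR_\alpha$-modules the two functors have the form $Y\mapsto\mathrm{pr}_*(\cK\otimes_{\cR_\alpha}Y)$ and $Y\mapsto\mathrm{pr}_*(\cK'\otimes_{\cR_\alpha}Y)$. Here $\cK,\cK'$ are $(\cR_\beta,\cR_\alpha)$-bimodules on $X_\beta\times X_\delta\times X_\alpha$ whose supports are finite over $X_\beta\times X_\delta$. Extend the functors and $\eta$ to equivariant quasi-coherent modules by filtered colimits.

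For a $T$-stable affine open subset $j:W\to X_\alpha$ put $Y_W=j_*j^*\cR_\alpha$. The map $\eta_{Y_W}$ commutes with right multiplication by homogeneous elements of $\cR_\alpha(W)$. So it is a bimodule map $\cK\to\cK'$ over $X_\beta\times X_\delta\times W$. By naturality for $Y_W\to Y_{W\cap W'}$, these maps glue to a map $\kappa(\eta):\cK\to\cK'$.

Suppose $\kappa(\eta)=0$. Each $j_*j^*Y$ is a quotient of a sum of shifts of $Y_W$, so $\eta$ vanishes on it. The module $Y$ embeds in the sum of the $j_*j^*Y$ over a finite cover by such open sets, and $\Phi_{A'}$ is exact. Hence $\eta_Y=0$. Thus $\kappa$ is injective.

\emph{Step 3: maps of kernels.}
The sheaf $\cK$ is the pushforward of $A\{\beta\}_\alpha$ along the closed embedding $(D_\beta,D_\gamma,D_\alpha)\mapsto(D_\beta,D_\gamma+D_\alpha,D_\alpha)$. If $\mu=0$, the same holds for $\cK'$. Then $\Hom(\cK,\cK')=\Hom(A,A')$, and $\kappa(\Phi_f)=f$ for every $f:A\to A'$. This settles the case $\mu=0$.

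If $\mu\neq0$, then $\cK'$ is the pushforward of
\[
\widetilde{\cK}=\cR_\beta e(\mu,\beta')\otimes_{\cR_\mu\boxtimes\cR_{\beta'}}\bigl(\cR_\mu\boxtimes A'\{\beta'\}_{\alpha'}\bigr)\otimes_{\cR_\mu\boxtimes\cR_{\alpha'}}e(\mu,\alpha')\cR_\alpha
\]
along the finite map
\[
(D_\mu,D_{\beta'},D_{\gamma'},D_{\alpha'})\longmapsto(D_\mu+D_{\beta'},\,D_{\gamma'}+D_{\alpha'},\,D_\mu+D_{\alpha'}).
\]
The image of $\kappa(\eta)$ is supported where $D_\alpha\le D_\delta$. So it generates a subsheaf of $\widetilde{\cK}$ supported where $D_\mu\le D_{\gamma'}$. This locus meets each slice $X_\mu\times\{\mathrm{pt}\}$ in a finite set. By (R2), on each chart $\widetilde{\cK}$ is a direct sum of copies of $\cO_{X_\mu}\boxtimes A'$. Since $\dim X_\mu>0$, (S2) shows that the subsheaf is zero. Hence $\eta=0$.
\end{proof}

Let $\sC\subset\sE$ be the full subcategory of objects isomorphic to finite direct sums of standard objects. By Proposition~\ref{prop_hom}, the K\"unneth formula and Schur's lemma~\eqref{eq_schur}, the exact functor
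\begin{equation}\label{eq_C}
\bigoplus_{(L,L')\in\mathbf B\times\mathbf B}\sH\lra\sE,\qquad(\cG_{L,L'})\longmapsto\bigoplus_{L,L'}\fK_{\cG_{L,L'}}\star\fF_L\star\fE_{L'},
\end{equation}
is fully faithful with essential image $\sC$. So $\sC$ is closed under kernels and cokernels in $\sE$.

\subsection{The category \texorpdfstring{$\sU$}{U} and its Grothendieck ring}

\begin{definition}
Let $\sU\subset\sE$ be the full subcategory of objects that have a finite filtration with standard quotients.
\end{definition}

The next lemma is a variant of Ringel's simplification argument~\cite{Rin}.

\begin{lem}\label{lem_filt}
The category $\sU$ is closed under kernels and cokernels in $\sE$. The category $\sC$ is closed under subobjects and quotients in $\sU$, and $K_0(\sC)\cong K_0(\sU)$.
\end{lem}

\begin{proof}
Let $f:\Phi\to\Psi$ be a morphism in $\sU$. First let $\Psi\in\sC$. We show that $\coker f\in\sC$ and $\ker f\in\sU$, by induction on the length of a filtration of $\Phi$. Let $\Phi_1\in\sC$ be its first term, $f_1=f|_{\Phi_1}$, and $f':\Phi/\Phi_1\to\coker f_1$ the induced map. Then $\coker f=\coker f'$, and $\ker f$ is an extension of $\ker f'$ by $\ker f_1$. This proves the claim, and also the statement on subobjects and quotients.

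In general, use induction on the length of a filtration of $\Psi$. Let $\Psi/\Psi'\in\sC$ be its last quotient. Let $g:\Phi\to\Psi/\Psi'$ and $h:\ker g\to\Psi'$ be induced by $f$. Then $\ker f=\ker h$, and $\coker f$ is an extension of $\coker g$ by $\coker h$.

The statement on $K_0$ now follows by d\'evissage~\cite[Section~5, Theorem~4]{Qui}.
\end{proof}

\begin{thm}[Abelian categorification of the Lusztig integral form]\label{thm_main}
Let $(a_{ij})$ be any symmetrizable generalized Cartan matrix and $\kk$ any algebraically closed field.
\begin{enumerate}
\item[(a)] $(\sU,\star)$ is an abelian monoidal category. The product is biexact and hom spaces are finite-dimensional.
\item[(b)] The functor $\cG\mapsto\fK_{\cG}$ is a monoidal equivalence of $\sH$ onto a Serre subcategory of $\sU$.
\item[(c)] There is an isomorphism of $\Z[I]$-graded $\cA$-algebras $\U_{\cA}\cong K_0(\sU)$ with
\[
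E_i^{(n)}\longmapsto[\fE_i^{(n)}],\qquad F_i^{(n)}\longmapsto[\fF_i^{(n)}],\qquad\bmat{K_i}{c}{n}\longmapsto[\fH_i(c,n)].
\]
\end{enumerate}
\end{thm}

\begin{proof}
(a) The category is abelian by Lemma~\ref{lem_filt}. Hom spaces are finite-dimensional in $\sC$ by~\eqref{eq_C}, and hence in $\sU$. An extension of exact functors is exact, so all objects of $\sU$ are exact functors and $\star$ is biexact on them.

It remains to show that a product of two standard objects lies in $\sU$. By~\eqref{eq_prod} and~\eqref{eq_comm} it has the form $\fK_{\cG}\star\fF_N\star\fE_M\star\fF_{N'}\star\fE_{M'}$. Filter $\fE_M\star\fF_{N'}$ by Proposition~\ref{prop_EF}, and use \eqref{eq_prod} and~\eqref{eq_comm} again. The quotients have the form~\eqref{eq_std} for some objects of $\sP$. Composition series of these objects refine the filtration to one with standard quotients.

(b) The functor is the summand $(\one,\one)$ of~\eqref{eq_C}. So it is fully faithful, and its image is closed under subobjects and quotients by Lemma~\ref{lem_filt}. An extension $\Phi$ of two objects in the image has invertible strength, by the five lemma. Hence $\Phi\cong(-)\circ\Phi(\one)=\fK_{\Phi(\one)}$.

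(c) By Lemma~\ref{lem_filt} and~\eqref{eq_C}, the map
\begin{equation}\label{eq_tri}
K_0(\sH)\otimes_{\cA}K_0(\sP)\otimes_{\cA}K_0(\sP)\lra K_0(\sU),\qquad[\cG]\otimes[N]\otimes[M]\longmapsto[\fK_{\cG}][\fF_N][\fE_M],
\end{equation}
is bijective. In particular $K_0(\sU)$ is $\cA$-free.

Proposition~\ref{prop_cartan}, Theorem~\ref{thm_half} and~\eqref{eq_prod} give homomorphisms from $\U^0_{\cA}$, $\U^-_{\cA}$ and $\U^+_{\cA}$ to $K_0(\sU)$ with the stated values on generators. For $\U^-_{\cA}$ we use the anti-isomorphism $F_i\mapsto E_i$ onto $\U^+_{\cA}$. The first two relations in~\eqref{eq_rel} hold by~\eqref{eq_comm} and the last claim of Proposition~\ref{prop_cartan}. The third holds by~\eqref{eq_ses} and the isomorphism preceding it. So we obtain a homomorphism $\theta:\U\to K_0(\sU)\otimes\Q(q)$.

The composite of $\theta$ with the surjection $\U^0\otimes\U^-\otimes\U^+\to\U$ is the bijection~\eqref{eq_tri}, tensored with $\Q(q)$. Hence $\theta$ is an isomorphism. It takes the generators of $\U_{\cA}$ into the subring $K_0(\sU)$, and by~\eqref{eq_tri} it takes $\U^0_{\cA}\U^-_{\cA}\U^+_{\cA}$ onto this subring. Thus $\theta(\U_{\cA})=K_0(\sU)$.
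\end{proof}

\begin{remark}
The elements $K_i$ and $K_i^{-1}$ are the classes of mutually inverse objects, given by the fibres of $\cO_{C_i}(1)$ at the two fixed points. For $\slt$, composing our isomorphism with the automorphism $E\mapsto F$, $F\mapsto-E$, $K\mapsto-K^{-1}$ gives one that restricts to the isomorphism of~\cite[Theorem~3.6]{Kh2} in its original normalization.
\end{remark}

\noindent{\bf Commutation of divided powers.}
Lusztig's formula for $E_i^{(a)}F_i^{(b)}$ lifts term by term.

\begin{cor}\label{cor_EF}
The object $\fE_i^{(a)}\star\fF_i^{(b)}$ has a filtration with quotients
\[
\fF_i^{(b-t)}\star\fH_i(2t-a-b,t)\star\fE_i^{(a-t)},\qquad t=\min(a,b),\dots,1,0 .
\]
The sequence~\eqref{eq_ses} does not split.
\end{cor}

\begin{proof}
Drop the index $i$. We have $P^{(n)}=\pi_*\cO(0,1,\dots,n-1)$ and $P^{(n)\psi}=\pi_*\cO(0,-1,\dots,1-n)$. So
\[
\Res_{b-t,t}P^{(b)}=P^{(b-t)}\boxtimes P^{(t)}(b-t),\qquad P^{(a)\psi}e(a-t,t)=P^{(a-t)\psi}\boxtimes P^{(t)\psi}(t-a).
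\]
As a bundle on $\PP^t$, $P^{(t)\psi}=\pi_*\cO(t-1,\dots,0)\otimes\cO(1-t)\cong[t]!\,\cO(1-t)$. By~\eqref{eq_nil} this gives $P^{(t)\psi}\otimes_{\cR_{ti}}P^{(t)}\cong\cO(1-t)$. The quotients in Proposition~\ref{prop_EF} are therefore $\fH(b-a,t)\star\fF^{(b-t)}\star\fE^{(a-t)}$, and~\eqref{eq_comm} puts them in the stated form.

If~\eqref{eq_ses} were split, $\fK_{\cO_{\PP^1}}\star\fE$ would be a summand of $\fE\star\fE\star\fF\cong[2]\,\fE^{(2)}\star\fF$. The latter is filtered by shifts of $\fK_{\cO_{\PP^1}(-1)}\star\fE$ and $\fF\star\fE^{(2)}$. By~\eqref{eq_C}, none of these receives a nonzero map from $\fK_{\cO_{\PP^1}}\star\fE$.
\end{proof}

\section{Nonequivariant sheaves and the Kostant form}\label{sec_noneq}

Let $\mathfrak g$ be the Lie algebra over $\Q$ with generators $e_i,f_i,h_i$ and the Chevalley--Serre relations for $(a_{ij})$. Its Kostant form $U_{\Z}(\mathfrak g)$ is the subring of $U(\mathfrak g)$ generated by all $e_i^n/n!$, $f_i^n/n!$ and $\binom{h_i}{n}$.

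Repeat the construction with $T$ replaced by the trivial group, and form $\XX$ using the embeddings $X_\nu\subset X_{\nu+i}$ given by multiplication by $v_i$. This is the one-step stabilization of~\cite[Section~5]{Kh2}. Denote the resulting categories by $\widetilde{\sH}$, $\widetilde{\sP}$ and $\widetilde{\sU}$.

\begin{thm}
The category $\widetilde{\sU}$ is abelian and monoidal, with biexact product and finite-dimensional hom spaces, and $K_0(\widetilde{\sU})\cong U_{\Z}(\mathfrak g)$.
\end{thm}

\begin{proof}
Apart from keeping track of shifts, the torus was used only in Proposition~\ref{prop_cartan} and Theorem~\ref{thm_half}. We replace these two statements.

The Hilbert polynomial $\cG\mapsto\chi\bigl(\cG\otimes\boxtimes_i\cO(h_i-1)\bigr)$ is multiplicative by the K\"unneth formula. It identifies $K_0(\widetilde{\sH})$ with the ring of integer-valued polynomials in the $h_i$. It takes $\cO_{X_{ni}}(c-n+1)$ to $\binom{h_i+c}{n}$, and it turns $\{\lambda\}$ into the substitution $h_i\mapsto h_i+\langle i,\lambda\rangle$.

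Forgetting equivariance gives a ring map $K_0(\sP)/(q-1)\to K_0(\widetilde{\sP})$. It is onto by Corollary~\ref{cor_gen} for $\widetilde{\sP}$. Let $S$ be a graded simple $R_\nu$-module on the standard chart, and let $\Gamma M$ denote the sections of $M$ on that chart. By the same corollary, $M\mapsto\dim\Hom_{R_\nu}(\Gamma M,S)$ is additive on $\widetilde{\sP}_\nu$. On $K_0(\sP_\nu)/(q-1)$ these functionals are dual to the basis of indecomposable graded projectives, by the proof of Theorem~\ref{thm_half}. So the map is also injective, and $K_0(\widetilde{\sP})\cong\U^+_{\cA}/(q-1)$. This ring is $\Z$-free, and over $\Q$ it is the enveloping algebra of the positive part of $\mathfrak g$~\cite[Section~33.1]{Lus}.

The proof of Theorem~\ref{thm_main} now applies, with $\Z\subset\Q$ in place of $\cA\subset\Q(q)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{EQ} B.~Elias and Y.~Qi, \emph{Actions of $\mathfrak{sl}_2$ on algebras appearing in categorification}, arXiv:2103.00048.
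\bibitem{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. 128 (1997).
\bibitem{GMSW} \'A.~Guti\'errez, \'A.~L.~Mart\'inez, M.~Szwej and M.~Wildon, \emph{A new bijective proof of the $q$-Pfaff--Saalsch\"utz identity with applications to quantum groups}, arXiv:2505.08422.
\bibitem{KK} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012).
\bibitem{Kh1} M.~Khovanov, \emph{Coherent sheaves on projective spaces and a lifting of the integral form of the Cartan subalgebra for quantum $\slt$}, arXiv:2608.09711.
\bibitem{Kh2} M.~Khovanov, \emph{A categorification of the integral form of the Cartan subalgebra for quantum $\slt$}, arXiv:2608.15327.
\bibitem{KL1} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory 13 (2009).
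\bibitem{KL2} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups II}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{KL3} M.~Khovanov and A.~Lauda, \emph{A categorification of quantum $\mathfrak{sl}(n)$}, Quantum Topol. 1 (2010).
\bibitem{KMZ} M.~Khovanov, \'A.~L.~Mart\'inez and F.~Zhou, \emph{Even and odd minimal categorifications of the nilpotent part of classical and quantum $\slt$}, arXiv:2609.04567.
\bibitem{Kock} A.~Kock, \emph{Strong functors and monoidal monads}, Arch. Math. 23 (1972).
\bibitem{Lau} A.~Lauda, \emph{A categorification of quantum $\slt$}, Adv. Math. 225 (2010).
\bibitem{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem{MM} R.~Maksimau and A.~Minets, \emph{KLR and Schur algebras for curves and semi-cuspidal representations}, arXiv:2010.01419.
\bibitem{Qin} F.~Qin, \emph{Quantum groups via cyclic quiver varieties I}, arXiv:1312.1101.
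\bibitem{Qui} D.~Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341, Springer, 1973.
\bibitem{Qun} S.~Qunell, \emph{Categorification of quantum boson algebras}, arXiv:2509.12163.
\bibitem{Rin} C.~M.~Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).
\bibitem{Rou} R.~Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.
\bibitem{Ver} L.~Vera, \emph{Categorification of the adjoint action of quantum groups}, arXiv:2001.11551.
\end{thebibliography}

\end{document}
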